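\documentclass{article}
\usepackage{amsmath,amssymb,mathrsfs,amsthm}
\usepackage{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\sX}{\mathscr{X}}\newcommand{\sY}{\mathscr{Y}}
\newcommand{\sU}{\mathscr{U}}\newcommand{\sS}{\mathscr{S}}
\newcommand{\sB}{\mathscr{B}}\newcommand{\sT}{\mathscr{T}}
\newcommand{\sA}{\mathscr{A}}\newcommand{\sP}{\mathscr{P}}
\newcommand{\cQ}{\mathcal{Q}}\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bZ}{\mathbb{Z}}\newcommand{\Ztr}{\mathbb{Z}_{\mathrm{tr}}}
\newcommand{\cube}{\overline{\square}}\newcommand{\ol}{\overline}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\CH}{\mathrm{CH}}
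\newcommand{\Nis}{\mathrm{Nis}}\newcommand{\dv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\MDM}{\underline{\mathbf{M}}\mathbf{DM}^{\mathrm{eff}}}

\title{Strict cube invariance and morphisms of motives with modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute morphisms in the Kahn--Miyazaki--Saito--Yamazaki category of motives with modulus by algebraic cycles, over any perfect field and without resolution of singularities.
First, we prove an analogue of Voevodsky's strict homotopy invariance: a left continuous cube invariant presheaf with reciprocity has cube invariant cohomology on log smooth pairs, where cohomology is taken over all blow-ups of the boundary.
We deduce that morphisms into the motive of any proper modulus pair are given by Suslin homology with modulus, up to an arbitrarily small change of the modulus, and that higher Chow groups with modulus of affine pairs are pro-representable.
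Finally, we show that in every positive characteristic the change of modulus is necessary.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be a perfect field. In V.~Voevodsky's category of motives, the group $\Hom(\bZ[n],M(X))$ is the Suslin homology of the smooth scheme $X$. This link between motives and algebraic cycles rests on his theorem that a homotopy invariant presheaf with transfers has homotopy invariant cohomology \cite{MVW}.

There are two extensions of this picture to pairs $\sX=(\ol X,X^\infty)$ of a scheme and a divisor. On the side of cycles, F.~Binda and S.~Saito \cite{BS} defined the higher Chow groups with modulus, and H.~Miyazaki \cite{Mi} proved that they are cube invariant. On the side of motives, B.~Kahn, Miyazaki, Saito and T.~Yamazaki \cite{KMSY1,KMSY3} built a category $\MDM$ by contracting the cube $\cube=(\bP^1,\infty)$. The problem of connecting the two sides is raised in \cite[\S1]{Mi}. In \cite{KMSY3}, morphisms into the motive of a smooth proper variety with \emph{empty} modulus are identified with higher Chow groups. The obstacle to going further is that the cohomology which governs $\MDM$ is
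\begin{equation}\label{coh}
H^i(\sX,G)=\varinjlim_{\ol X'\to\ol X}H^i_\Nis(\ol X',G),
\end{equation}
where the limit runs over all proper modifications along $X^\infty$, however singular.

We consider the following questions.
\begin{itemize}
\item[Q1.] If $G$ is cube invariant, is \eqref{coh} cube invariant? Can it be computed without blowing up?
\item[Q2.] Are the morphisms of $\MDM$ described by cycles with modulus?
\item[Q3.] For proper $\sX$, is $\Hom(\bZ,M(\sX))$ exactly the Chow group $\CH_0(\ol X|X^\infty)$?
\end{itemize}
Q1 is posed in \cite[Question 1]{KMSY1} and in the introductions of \cite{KMSY3} and \cite{BRS}.

We allow rational multiplicities and write $\sX^{(c)}=(\ol X,cX^\infty)$. A presheaf with transfers $G$ is called \emph{overconvergent} if it has $M$-reciprocity and is left continuous, the latter meaning $G(\sX)=\varinjlim_\epsilon G(\sX^{(1-\epsilon)})$ (Definition \ref{def-oc}). A pair is \emph{log smooth} if $\ol X$ is smooth and $|X^\infty|$ has strict normal crossings. Our first result concerns Q1.

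\begin{thm}\label{main-1} (Strict cube invariance. See Theorem \ref{strict} and Corollary \ref{blowup})
Let $G$ be an overconvergent cube invariant presheaf and let $\sY$ be a log smooth modulus pair. Then
\[
H^i(\sY,G)\xrightarrow{\cong}H^i(\sY\otimes\cube,G)\qquad\text{for all }i.
\]
If $G$ is moreover a semipure sheaf, then $H^i_\Nis(\ol Y,G)\cong H^i(\sY,G)$.
\end{thm}

Saito \cite{Sa} proved cube invariance of the cohomology of semipure sheaves on a \emph{fixed} log smooth model, and we use his work to control the interior. Invariance under blow-ups with smooth centres was proved by S.~Kelly and Miyazaki \cite{KeM}, J.~Koizumi \cite{Ko} and A.~Shiho \cite{Sh}, and we take the condition of left continuity from \cite{Ko}. These authors obtain consequences for $\MDM$ by assuming resolution of singularities, while \cite{KMS} avoids that assumption by changing the category. Theorem \ref{main-1} treats all blow-ups, and its first assertion needs no semipurity. Both points are needed for Q2.

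Let $C_\ast$ be the na\"ive cubical Suslin complex. For proper $\sX$, let $H^S_n(\sX)=H_n(C_\ast\Ztr(\sX)(k))$ be the Suslin homology with modulus \cite{RY}, and put $\Ztr^+(\sX)=\bigcup_{\epsilon>0}\Ztr(\sX^{(1+\epsilon)})$.

\begin{thm}\label{main-2} (Morphisms and cycles. See Theorem \ref{hom} and Corollary \ref{cycles})
Let $\sX$ be any proper modulus pair. For every log smooth modulus pair $\sY$,
\[
\mathbb H^{i}(\sY,C_\ast\Ztr^+(\sX))\cong\Hom_{\MDM}(M(\sY),\Ztr^+(\sX)[i]).
\]
Consequently, the kernels and cokernels of the maps
\[
H^S_n(\sX^{(m)})\longrightarrow\Hom_{\MDM}(\bZ[n],M(\sX^{(m)}))
\]
are killed by the transition from $m+1$ to $m$.
\end{thm}

Combined with the moving lemma of W.~Kai and Miyazaki \cite{KaM}, the same method represents the pro-groups $\{\CH_r(\ol X|mX^\infty,n)\}_m$ in $\MDM$ for affine $\ol X$. It also represents the cohomology of every reciprocity sheaf (Corollary \ref{rsc}).

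The answer to Q3 is negative, so the change of modulus above cannot be removed.

\begin{thm}\label{main-3} (Sharpness. See Theorem \ref{counter})
Suppose $\mathrm{char}(k)=p>0$, and let $H\subset\bP^2$ be a line. The map
$\CH_0(\bP^2|pH)\to\Hom_{\MDM}(\bZ,M(\bP^2,pH))$
is not injective. In particular, Theorem \ref{main-1} is false without left continuity.
\end{thm}

The example exploits the difference between logarithmic and non-logarithmic conductors, for which see \cite{KeS,RS}. We do not determine $\Hom(\bZ[n],M(\sX))$ for one fixed modulus. In characteristic zero every pair is isomorphic to a log smooth one. In characteristic $p$ we do not know whether the hypothesis on the source $\sY$ can be dropped.

The proof of Theorem \ref{main-1} replaces resolution of singularities by non-archimedean analysis. The key case is that of a presheaf which vanishes generically. A rigidity lemma (Lemma \ref{rigidity}) turns its sections into functions on a Berkovich space. These satisfy a residue theorem (Theorem \ref{residue}), hence a Cauchy formula, hence an analogue of Tate's acyclicity theorem. Fibring by discs follows M.~van der Put \cite{vdP}, and J.~Ayoub \cite{Ay} studied the homotopy invariant case for overconvergent presheaves on rigid varieties. Our correspondences are variants of Voevodsky's \cite[Lectures 21--22]{MVW}. In \S\ref{sec-strict} we pass to arbitrary multiplicities using the difference of two consecutive power maps, a device from \cite[\S3]{Mi}.

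\section{Presheaves on modulus pairs}

\subsection{Preliminaries on pairs}

\begin{dfn}
A \emph{pair} $\sX=(\ol X,X^\infty)$ is a separated $k$-scheme of finite type with a positive rational multiple of an effective Cartier divisor, such that the \emph{interior} $\sX^\circ=\ol X-|X^\infty|$ is smooth. It is a \emph{modulus pair} if $X^\infty$ is Cartier. We view smooth schemes as pairs with zero divisor, and put $\sX\otimes\sY=(\ol X\times\ol Y,X^\infty\times\ol Y+\ol X\times Y^\infty)$.
\end{dfn}

A \emph{valued point} is a point with values in a field carrying a valuation $|\cdot|$ of any rank which is trivial on $k$. For a valued point $x$ of $\sX^\circ$, put $\rho_\sX(x)=|f(x)|^{-a}$ if $x$ has a centre on $\ol X$ near which $X^\infty=a\dv f$. Put $\rho_\sX(x)=\infty$ if $x$ has no centre.

A \emph{morphism} $\sY\to\sX$ is a finite correspondence of the interiors such that $\rho_\sX\le\rho_\sY$ at all valued points of its support. By the valuative criterion and the containment lemma, this is the definition of \cite{KMSY1}. A \emph{model} of $\sX$ is a pair obtained by pullback along a proper modification which is an isomorphism over $\sX^\circ$. It is isomorphic to $\sX$. An \emph{open subpair} is an open subscheme of a model. We often specify a pair by its interior and a formula for $\rho$, since maxima, minima and subpairs such as $\{|g|\le\rho^a\}$ are realized on blow-ups.

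\subsection{Overconvergent presheaves}

A \emph{presheaf} is an additive contravariant functor from pairs to abelian groups. We extend presheaves to pro-pairs by colimits. For a function field $K$ over $k$, we write $\sX_K$ for the pro-pair $\{\sX\otimes S\}$, where $S$ runs over the smooth varieties with function field $K$.

Define $H^i(\sX,G)$ by \eqref{coh}, sheafifying $G$ on each model. By \cite[Theorem 4.6.3]{KMSY1} these are the Ext groups from $\Ztr(\sX)$ in the category of sheaves with transfers. In particular they are presheaves, and $G^\#=H^0(-,G)$ is the sheafification of $G$. Rational multiplicities cause no difficulty here, since multiplying all divisors by $N$ identifies the pairs with denominator $N$ with modulus pairs. We call $G$ \emph{separated} if $G\subset G^\#$.

\begin{dfn}\label{def-oc}
A presheaf $G$ is \emph{overconvergent} if for every pair $\sX$:
\begin{itemize}
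\item[(R)] $\varinjlim_nG(\ol X,X^\infty+nZ)=G(\ol X-Z,X^\infty)$ for every effective Cartier divisor $Z$ supported in $|X^\infty|$;
\item[(L)] $\varinjlim_{\epsilon\to0}G(\sX^{(1-\epsilon)})=G(\sX)$.
\end{itemize}
It is \emph{cube invariant} if $G(\sX)=G(\sX\otimes\cube)$, and \emph{semipure} if $G(\sX)\subset G(\sX^\circ)$, for all $\sX$.
\end{dfn}

Condition (R) is the $M$-reciprocity of \cite{Sa}. It implies that every section comes from a proper pair with the same interior. Overconvergent presheaves are stable under kernels and colimits. Cube invariant presheaves are stable under subobjects and quotients. For a presheaf with transfers $F$ on smooth schemes, put $\omega^\ast F(\sX)=F(\sX^\circ)$.

\subsection{Local pairs}

Let $\xi$ be a point of the Riemann--Zariski space $\mathrm{RZ}(\sX)$, the limit of all models. The Nisnevich neighbourhoods of $\xi$ in the models form a pro-pair $\sS=\sS_\xi$, called a \emph{local pair}. Exactness of sheaves is tested on local pairs.

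Let $R$ be the henselian local ring of $\sS$, and let $f$ be a local equation of the boundary. By \cite[\S2]{Te}, $R$ is a semi-valuation ring. That is, $A=R[1/f]$ is a henselian local ring, its maximal ideal $\mathfrak m$ lies in $R$, and $V=R/\mathfrak m$ is a henselian valuation ring of $K=A/\mathfrak m$. The ring $A$ is ind-\'etale over $\sX^\circ$. We write $\sS_0$ for the local pair with ring $V$. If $\xi$ is in the interior, then $R=A$ and $V=K$.

The constructible topology on valuations is quasi-compact, so an inequality which holds at all valued points over $\sS$ holds over some neighbourhood. Hence morphisms out of $\sS\otimes\sY$ are characterized by the same inequality as before.

\begin{lem}\label{closed}
A finite correspondence from $\Spec A$ to $\sY^\circ$ is a morphism $\sS\to\sY$ if and only if $\rho_\sY\le\rho_\sS$ at the points of its support over $K$, taken with the valuations extending $V$.
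\end{lem}
\begin{proof}
Only sufficiency needs proof. A component of the support is the spectrum of a local domain $A'$ finite over $A$. Let $R'\subset A'$ be the preimage of the valuation ring $V'$ of its residue field. Since $V'$ is integral over $V$ and $\mathfrak m_{A'}$ is integral over $\mathfrak m$, the ring $R'$ is integral over $R$. The coordinate ring of an affine neighbourhood in $\ol Y$ of the centre of $V'$ maps into $R'$. After clearing denominators, the ratio of the equations of the two divisors also lies in $R'$. This gives the inequality for every valuation on $A'$ bounded by $1$ on $R$.
\end{proof}

\begin{lem}\label{coh-oc}
If $G$ is overconvergent, so is $H^i(-,G)$. Moreover, $H^i(\sX,\omega^\ast F)=H^i_\Nis(\sX^\circ,F)$.
\end{lem}
\begin{proof}
The site computing \eqref{coh} depends only on $|X^\infty|$, and its cohomology commutes with filtered colimits. This gives (L). Let $j$ be the inclusion of the complement of a divisor $Z\subset|X^\infty|$, with local equation $z\in R$. Then $R[1/z]$ is the preimage of $V[1/z]$ in $A$. It is again a henselian semi-valuation ring, so all its modifications and Nisnevich covers have sections. Therefore $j_\ast$ is exact and commutes with sheafification. This proves (R), and the last assertion is the case $|Z|=|X^\infty|$.
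\end{proof}

\section{Acyclicity at the boundary}

\begin{dfn}\label{def-bd}
An overconvergent presheaf $Q$ is a \emph{boundary presheaf} if:
\begin{itemize}
\item[(1)] $Q(\Spec K)=0$ for every function field $K$;
\item[(2)] for every proper $\sX$ and $q\in Q(\sX)$ there is $c>0$ such that $H_0^\ast q=H_1^\ast q$ for all morphisms $H:\sY\otimes\cube^{(c)}\to\sX$, where $H_0,H_1$ are the restrictions to $0,1$.
\end{itemize}
\end{dfn}

In this section $Q$ is a boundary presheaf. Put $\sA_a=(\bA^1,a\{0\})$, and let $T$ denote a finite product of copies of $\bA^1$ and $\Gm$. Our goal is the following theorem, proved in \S\ref{sec-tate}.

\begin{thm}\label{tate}
Suppose $Q$ is separated. Let $\sT=\sA_a\otimes T$ with $a>0$, and let $K$ be a function field. Then $H^0(\sT_K,Q)=Q(\sT_K)$ and $H^i(\sT_K,Q)=0$ for $i>0$.
\end{thm}

\subsection{Rigidity lemma}

\begin{lem}\label{rigidity}
For every local pair $\sS$, the map $Q(\sS)\to Q(\sS_0)$ is injective. In particular, $Q^\#$ vanishes on smooth schemes.
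\end{lem}
\begin{proof}
By (R), an element of $Q(\sS)$ has the form $x^\ast q$. Here $q\in Q(\sX)$ for a projective pair $\sX$ with connected affine interior $X$ of dimension $d$, and $x\in X(A)$ is a morphism $\sS\to\sX$. By Lemma \ref{closed}, any $x'\in X(A)$ congruent to $x$ modulo $\mathfrak m$ is also a morphism. We claim that $x'^\ast q=x^\ast q$. This suffices: as $k$ is perfect, $A$ has a coefficient field, and we can take for $x'$ the composite $\sS\to\sS_0\to\sX$.

Choose a dense open $X_1\subset X$ with $q|_{X_1}=0$. By transfers, we may pass to finite extensions of $k$ of two large coprime degrees. A general projection then gives a finite map $\pi:\ol X\to\bP^d$ which is \'etale along $x$. Choose an affine chart containing $\pi(x)$ whose $d$ coordinate points at infinity avoid $\pi(\ol X-X_1)$. By Hensel's lemma we can change one coordinate at a time. So we may assume that $\pi(x)$ and $\pi(x')$ differ in a single coordinate $t$. Put $\epsilon=t(x')-t(x)\in\mathfrak m$.

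Let $C\subset\ol X_A$ be the preimage of the line through $\pi(x)$ in the direction of $t$, and let $E$ be the preimage of its point at infinity. Then $E$ is an ample Cartier divisor on $C$, supported on constant points of $X_1$. The sections $x,x'$ are Cartier divisors on $C$. Take $c$ as in Definition \ref{def-bd}, and an effective Cartier divisor $D\ge c^{-1}X^\infty$ with support $|X^\infty|$. Since $C-E$ is affine, for large $m$ there is $h\in\Gamma(C,\mathcal O(x+mE))$ which vanishes on $D$ and satisfies $((t-t(x))h)|_{x'}=-1$.

Let $H\subset C\times\bA^1_\tau$ be the zero scheme of the section $1+\tau\epsilon h$. It is proper over $\bA^1_A$ and lies in the affine scheme $X\times\bA^1_A$, where it is locally cut out by $d$ equations. So it is finite and flat. We have
\[
H_0=x+mE,\qquad H_1=x'+E',\qquad E'\equiv mE \bmod\mathfrak m .
\]
Both $E$ and $E'$ are morphisms $\sS\to X_1$ by Lemma \ref{closed}, so they kill $q$. It remains to show that $H$ is a morphism $\sS\otimes\cube^{(c)}\to\sX$.

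Let $(y,\tau)$ be a valued point of $H$ over $\sS$, and put $\rho=\rho_\sS$. The elements bounded by a power of $\rho$ form a valuation ring $O$ containing the image of $A$. Since $\epsilon/f^n\in R$ for all $n$, we have $|\epsilon b|\le1$ for $b\in O$. Extend $y$ to an $O$-point of $C$, with closed point $\bar y$. If $\bar y$ lies on $H_0$, then $\rho_\sX(y)=\rho_\sX(\bar y)\le\rho$, because $H_0$ is a morphism. Otherwise $h(y)/f_D(y)\in O$, where $f_D$ is an equation of $D$ at the centre of $y$. Then $|\tau|^{-1}=|\epsilon h(y)|\le|f_D(y)|$, so $\rho_\sX(y)\le|\tau|^c$.
\end{proof}

\subsection{Sheaves on Berkovich spaces}

Give $k$ the trivial absolute value, and put
\[
\sX_\eta=\{x\in(\sX^\circ)^{\mathrm{an}}\mid\rho_\sX(x)=2\}.
\]
This is a compact Hausdorff space. Its points are the boundary points of $\mathrm{RZ}(\sX)$ at which $V$ has rank one. Taking the rank one generization defines a continuous map $\sigma$ from the boundary of $\mathrm{RZ}(\sX)$ onto $\sX_\eta$.

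\begin{prop}\label{berk}
There is a sheaf $\cQ$ on $\sX_\eta$ with stalks $Q(\sS_x)$ such that $H^i(\sX,Q)=H^i(\sX_\eta,\cQ)$. It is compatible with restriction to open subpairs.
\end{prop}
\begin{proof}
By Lemma \ref{rigidity}, the complex of sheaves $\sU\mapsto R\Gamma(\sU,Q)$ on $\mathrm{RZ}(\sX)$ is supported on the boundary. We compute the stalk at $x$ of its image under $R\sigma_\ast$.

Let $\sU\ni x$ be the complement of a closed subscheme of a model, and let $|z|$ be the maximum of the absolute values of local generators of its ideal. Put $\sU_\delta=\{|z|\ge\rho^{-\delta}\}$. It contains $\sigma^{-1}\{|z|>2^{-\delta}\}$, and the compact sets $(\sU_\delta)_\eta$ have intersection $\{x\}$ as $\sU$ and $\delta$ vary. So the stalk has cohomology $\varinjlim_{\sU,\delta}H^i(\sU_\delta,Q)$.

For overconvergent $G$ we have $\varinjlim_\delta G(\sU_\delta)=G(\sU)$. Indeed, for any $\delta_0$, conditions (L) and (R) express $G(\sU)$ as the colimit of the values of $G$ on $\sU_{\delta_0}$ with $\rho$ replaced by $\rho^{1-\epsilon}|z|^{-n}$. This pair receives a morphism from $\sU_\delta$ for $\delta\le\min(\delta_0,\epsilon/n)$, which gives the inverse map.

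By Lemma \ref{coh-oc}, the stalk therefore has cohomology $\varinjlim_\sU H^i(\sU,Q)$. This is the Nisnevich cohomology of the local ring of $\mathrm{RZ}(\sX)$ at $x$. All its non-closed points lie over the interior, where $Q^\#=0$. So we obtain $Q(\sS_x)$ in degree zero and nothing else.
\end{proof}

A \emph{test field} $L$ is the henselization of a function field at a real absolute value, trivial on $k$, whose value group contains a non-zero rational power of $2$. It defines a local pair with $\rho=2$, and we write $Q(L)$ for the value of $Q$ on it. Finite extensions of test fields are test fields.

Let $s\in\cQ(\Omega)$ with $\Omega$ open. An $L$-point $y$ of $\Omega$ gives a \emph{value} $s(y)\in Q(L)$. Using transfers, we also get a value $s(z)$ on each zero-cycle $z$ over $L$ supported in $\Omega$. Lemma \ref{rigidity} says:
\begin{equation}\label{values}
\text{if the values of $s$ over a point $x$ vanish, then $s$ vanishes near $x$.}
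\end{equation}
Suppose that a morphism $\Gamma:\sX'\to\sX$ carries $\sX'_\eta$ into $\sX_\eta$. Then $y\mapsto s(\Gamma(y))$ is a section $\Gamma^\ast s$ on the open set $\{y\mid\Gamma(y)\subset\Omega\}$. Indeed, by Lemma \ref{closed}, near such a point $\Gamma$ maps an open subpair into an open subpair on which $s$ is defined, and $Q^\#$ has transfers.

For a pair $\sB$, let $\bA^n_\sB\subset(\sB\otimes(\bP^1)^n)_\eta$ be the analytic affine space over $\sB_\eta$. A subscript $b$ denotes the fibre over a point $b$ of $\sB_\eta$.

\begin{cor}\label{const}
Let $\Omega\subset\bA^n_\sB$ be open and let $s\in\cQ(\Omega)$.
\begin{itemize}
\item[$\mathrm{(a)}$] For compact $Z\subset\Omega$ there is $r>0$ such that $s(b,y)=s(b,y')$ for all test fields $L$ and all $L$-points with $(b,y)\in Z$ and $|y-y'|\le r$.
\item[$\mathrm{(b)}$] For $n=1$ and a fixed $L$-point $b$, the function $s(z)$ is locally constant on the effective divisors $z\subset\Omega_b$ of given degree.
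\item[$\mathrm{(c)}$] Any $q\in Q(\sX)$ is locally constant on $\{y\in\sX^\circ(L)\mid\rho_\sX(y)\le2\}$.
\end{itemize}
\end{cor}
\begin{proof}
For (a), apply \eqref{values} to $s(b,y+v)-s(b,y)$ along $Z\times\{v=0\}$. For (b), apply (a) to the pullback of $s$ by the universal divisor. For (c), spread $y$ out to a morphism $\sB'\to\sX$, where $\sB'$ has $L$ as a local pair. Then apply \eqref{values} to $\mathrm{pr}_2^\ast q-\mathrm{pr}_1^\ast y^\ast q$ on $\sB'^\circ\times\sX^\circ$ with $\rho=\max(\rho_{\sB'},\rho_\sX)$.
\end{proof}

\subsection{A residue theorem}

\begin{thm}\label{residue}
Let $Z\subset\Omega\subset\bA^1_\sB$ with $Z$ compact and $\Omega$ open, and let $s\in\cQ(\Omega)$. There is $\epsilon>0$ with the following property. If $L$ is a test field, $b$ is an $L$-point of $\sB_\eta$, and $g\in L(t)$ satisfies $|g-1|\le\epsilon$ on $\bP^{1,\mathrm{an}}-Z_b$, then $s(\dv g)=0$.
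\end{thm}

There are two difficulties. The section $s$ comes from the presheaf $Q$ only on \'etale neighbourhoods, which have arbitrary genus. Also, $\epsilon$ must be independent of $b$. We treat them in turn, starting with a form of Runge's theorem.

\begin{lem}\label{runge}
Let $L$ be henselian with a non-trivial real absolute value. Let $Y_1,Y_2$ be disjoint compact subsets of $\bP^{1,\mathrm{an}}_{\widehat L}$ which do not cover it. There is $\psi\in L(t)$ with $|\psi|<1$ on $Y_1$ and $|\psi|>1$ on $Y_2$. We may require zeros at finitely many given closed points of $Y_1$, and poles at finitely many given closed points of $Y_2$.
\end{lem}
\begin{proof}
Enlarge $Y_1,Y_2$ to disjoint affinoids. Rational functions are dense in the affinoid algebra of their union \cite[\S2.2]{FvdP}. Take $\chi\in L(t)$ close to $0$ on $Y_1$ and to $1$ on $Y_2$, and put $\psi=\chi/(1-\chi)$. For the last assertion, multiply a high power of $\psi$ by a function with the required zeros and poles and no others on $Y_1\cup Y_2$.
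\end{proof}

Fix $L$ and $b$. We say that a homomorphism $\mu:L(t)^\times\to Q(L)$ is \emph{carried by} a finite set $S\subset\bP^{1,\mathrm{an}}_{\widehat L}$ if, for every compact neighbourhood $\Sigma$ of $S$, there is $\epsilon>0$ such that $\mu(g)=0$ whenever $|g-1|\le\epsilon$ on $\Sigma$.

\begin{lem}\label{fibre}
For a strictly affinoid domain $W\subset\Omega_b$, the homomorphism $\mu_W(g)=s(\dv(g)|_W)$ is carried by the boundary $\partial W$.
\end{lem}
\begin{proof}
\emph{Step 1: small $W$.} By (L) and (R), the germ of $s$ at $\xi\in\Omega$ comes from some $q\in Q(\sX')$. Here $\sX'$ is proper, its interior $X'$ is \'etale over $\sB^\circ\times\bA^1$, and $\xi$ has a lift $\xi'$ with the same completed residue field and with $\rho_{\sX'}(\xi')<2$. By \cite[Theorem 3.4.1]{Be2}, a neighbourhood of $\xi'$ maps isomorphically onto a neighbourhood of $\xi$. Shrink it so that on it $\rho_{\sX'}<2$ and $s,q$ have the same values. Call $W$ \emph{small} if it lies over such a neighbourhood.

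Let $W$ be small. We may assume it is connected. Then $W\subset C^{\mathrm{an}}$, where $C$ is the regular compactification of a component of the curve $X'_b$. Choose $c$ for $q$, and a divisor $\mathfrak n\ge c^{-1}X'^\infty|_C$ with support $C-X'_b$. Given $\Sigma$, write $C^{\mathrm{an}}=W\cup W'$, where $W'$ is a finite union of affinoids, $W\cap W'\subset\Sigma$ and $W\not\subset W'$. Take an effective divisor $P$ on $C$, supported in $W-W'$, with $H^1(C,\mathcal O(P-\mathfrak n))=0$. By GAGA and Mayer--Vietoris, the map of Banach spaces
\[
\mathcal O(P)(W)\oplus\mathcal O(-\mathfrak n)(W')\to\mathcal O(W\cap W'),\qquad(a,a')\mapsto a-a'
\]
is surjective. If $|g-1|\le\epsilon$ on $\Sigma$, then $(a,a')\mapsto ga-a'$ is a small perturbation of it. By the open mapping theorem, for small $\epsilon$ we can solve $ga-a'=1-g$ with $\|a\|,\|a'\|=O(\epsilon)$, uniformly in $g$.

The functions $g(1+a)$ and $1+a'$ glue to a section $g'$ of $\mathcal O(P-\dv(g)|_W)$ which is congruent to $1$ modulo $\mathfrak n$. Such sections form a finite-dimensional affine space defined over $L$. After a small change we may thus assume $g'\in L(C)$. We have
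\[
\dv g'=\dv(g)|_W+P'-P,
\]
where the effective divisor $P'$ tends to $P$ as $\epsilon\to0$. So $s(P')=s(P)$ for small $\epsilon$, by Corollary \ref{const}(b).

Put $\tau=1/(1-g')$. For small $\epsilon$, the choice of $\mathfrak n$ gives $\rho_{\sX'}\le|\tau|^c$ on $W'$. Hence $\rho_{\sX'}\le2\max(1,|\tau|)^c$ at all $\ol L$-points. The inequality passes to all valued extensions of $L$ by model completeness of algebraically closed valued fields. It passes to valuations trivial on $L$ by coarsening. So, unless $g'$ is constant, the transposed graph of $\tau$ is a $\cube^{(c)}$-homotopy in $\sX'$ from the poles of $g'$ to its zeros. Thus $q(\dv g')=0$, and $\mu_W(g)=0$.

\emph{Step 2: if $\mu$ is carried by $S$ and by $S'$, it is carried by $S\cap S'$.} Take disjoint small compact neighbourhoods $\Sigma,Y,Y'$ of $S\cap S'$, $S-S'$ and $S'-S$. Choose $\epsilon<1$ which works for both $\Sigma\cup Y$ and $\Sigma\cup Y'$, and let $|g-1|\le\epsilon$ on $\Sigma$. Apply Lemma \ref{runge} to $\Sigma\cup Y$ and $Y'$, putting zeros at the poles of $g$ in the first set and poles at the zeros of $g$ in the second. Put $g_1=(1+g\psi^m)/(1+\psi^m)$. As $m\to\infty$, we have $g_1\to1$ on $\Sigma\cup Y$ and $g/g_1\to1$ on $Y'$. So $\mu(g)=\mu(g_1)+\mu(g/g_1)=0$.

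\emph{Step 3.} Cover $W$ by finitely many small affinoids $W_i\subset W$. By inclusion--exclusion and Step 1, $\mu_W$ is carried by $\bigcup\partial W_i$. For any given point outside $\partial W$, the cover can be chosen so that this set avoids the point. Step 2 concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{residue}]
We cut $g$ off along a circle, in the manner of the Shnirelman integral. By compactness, it suffices to treat those $b$ which lie over a neighbourhood of a given $b_0\in\sB_\eta$. We may assume $Z_{b_0}\ne\emptyset$.

By Lemma \ref{runge}, there is a rational function $\theta$ on the fibre over $b_0$ with $|\theta|<1$ on $Z_{b_0}$ and $|\theta|>1$ outside $\Omega_{b_0}$. After a perturbation, $\theta$ is separable and has coefficients in the algebraic residue field of $b_0$. Replace it by $\pi\theta^N$, where $\pi$ is a constant with $0<|\pi|<1$ and $N$ is large and invertible in $k$. Then $\theta$ is \'etale where $|\theta|=1$. Lift its coefficients to a neighbourhood of $b_0$.

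Over a compact neighbourhood of $b_0$ these properties persist, and $\{|\theta|\le\lambda\}\subset\Omega$ for some rational power $\lambda>1$ of $2$. The set $\Sigma=\{|\theta|=1\}$ is compact. So there are $r,\kappa>0$ such that, on the closed disc $D(y,r)$ around any point $y$ of any fibre of $\Sigma$,
\[
|\theta(y_1)-\theta(y_2)|=|\theta'(y)|\,|y_1-y_2|<1,\qquad|\theta'(y)|\ge\kappa .
\]
Shrink $r$ so that Corollary \ref{const}(a) holds for $\Sigma$, and take $\epsilon<\kappa r$.

Let $g$ be as in the theorem, and put $g_m=(g+\theta^m)/(1+\theta^m)$ for $m$ invertible in $k$. Where $|\theta|>1$ we have $|g_m-1|\le\epsilon|\theta|^{-m}$. Lemma \ref{fibre} for $W=\{|\theta|\le\lambda\}$ therefore gives $s(\dv g_m)=0$ for large $m$. This divisor has two parts.

Where $|\theta|<1$, the poles of $g_m$ are those of $g$. Its zeros lie in $Z_b$, and they tend to the zeros of $g$ with their multiplicities. By Corollary \ref{const}(b), this part contributes $s(\dv g)$ for large $m$.

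On $\Sigma_b$, the zeros and poles are the roots of $\theta^m+g$ and of $\theta^m+1$. Let $y$ be a root of either. Then $|\theta(y)^m+1|\le\epsilon$, and on $D(y,r)$ the function $\theta^m$ multiplies distances by $|\theta'(y)|$. Since $|g-1|\le\epsilon<|\theta'(y)|r$ there, each of the two functions has exactly one root in $D(y,r)$, and it is simple. The resulting bijection between the roots commutes with the Galois group, so paired roots have the same residue field. By the choice of $r$, this part contributes zero. Hence $s(\dv g)=0$.
\end{proof}

\subsection{Proof of acyclicity}\label{sec-tate}

Let $\psi(t)$ be a relative endomorphism of $\bP^1$ with a pole at $\infty$, and let $m\ge2$. The zero divisors of
\[
\alpha=\psi^m+(t-x),\qquad\beta=\psi^m(t-x)+1,\qquad\gamma=\psi^m+1
\]
are finite correspondences $\Gamma_\alpha,\Gamma_\beta,\Gamma_\gamma$ from the $x$-line to the $t$-line. Put $g_x=\alpha\beta/((t-x)\gamma^2)$ and $\langle v\rangle=\max(|v|,|v|^{-1})$. With $u=t-x$ we have $g_x-1=\psi^m(u+u^{-1}-2)/(1+\psi^m)^2$. Thus
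\begin{equation}\label{cauchy}
\dv g_x=\Gamma_\alpha(x)+\Gamma_\beta(x)-2\Gamma_\gamma-[x],\qquad
|g_x-1|\le\langle t-x\rangle\langle\psi\rangle^{-m}\ \text{ if }|\psi|\ne1 .
\end{equation}

\begin{prop}\label{higher}
For every pair $\sB$, the sheaf $\cQ$ has no higher direct images under $(\sB\otimes T)_\eta\to\sB_\eta$.
\end{prop}
\begin{proof}
Write $T=U\times T'$ with $U=\bA^1$ or $\Gm$, and let $\mathcal F$ be the direct image of $\cQ$ along $T'$. By induction and proper base change for compact spaces, it suffices to show that $\mathcal F$ is acyclic on the closed unit disc $D$, and on the unit circle, over each $b\in\sB_\eta$. The disc has dimension one \cite[Theorem 3.2.6]{Be1}, and the circle is closed in it. So we only need $H^1(D,\mathcal F)=0$.

In dimension one, every open cover is refined by the union of two finite families of pairwise disjoint closed sets. Hence a given class comes from some $s\in\mathcal F(D_1\cap D_2)$, for a closed cover $D=D_1\cup D_2$. We may assume that $D_2$ contains the Gauss point. Extend $s$ to a compact neighbourhood $Z$ of $D_1\cap D_2$ in the affine line, and put
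\[
Y_1=D_1-\mathrm{Int}(Z),\qquad Y_2=(D_2\cup\{|t|>1\})-\mathrm{Int}(Z).
\]
These are disjoint compact subsets of the projective line. Take $\psi$ as in Lemma \ref{runge}, with a pole at $\infty$, and spread it out near $b$ after a perturbation.

By compactness, $|t-x|$ is bounded below on the fibre products $Y_1\times D_2$ and $Y_2\times D_1$. For $x\in D$ and $t\in Y_1\cup Y_2$, it is bounded above by a constant times $\langle\psi\rangle$. So for large $m$, the interior of $Z$ contains $\Gamma_\alpha(D_2)$, $\Gamma_\beta(D_1)$ and $\Gamma_\gamma$. Moreover $g_x\to1$ on $Y_1\cup Y_2$, uniformly for $x\in D_1\cap D_2$. Apply Theorem \ref{residue} over the base $\sB\otimes T'$. By \eqref{values} and \eqref{cauchy}, for one large $m$ we get
\[
s=\Gamma_\alpha^\ast s+(\Gamma_\beta-2\Gamma_\gamma)^\ast s .
\]
The first term extends to $D_2$ and the second to $D_1$, so the class vanishes.
\end{proof}

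\begin{proof}[Proof of Theorem \ref{tate}]
Let $u$ be the coordinate of $\sA_a$. As $S$ shrinks to $\Spec K$, the spaces $(\sA_a\otimes S)_\eta$ shrink to one point. Its test field $L$ is the henselization of $K(u)$ at $u=0$. Propositions \ref{berk} and \ref{higher} give the vanishing. It remains to lift a section $s\in H^0(\sT_K,Q)$ to $Q(\sT_K)$.

First let $T$ be a point. Then $s\in Q(L)$ comes from some $q\in Q(C,a\,c_0)$, where $(C,c_0)$ is an affine Nisnevich neighbourhood of $0\in\bA^1_K$ with $u^{-1}(0)=c_0$. Choose a finite map $\phi:C\to\bA^1_K$ with $\phi\equiv u \bmod u^N$. Its transpose is a morphism $(\sA_a)_K\to(C,a\,c_0)$. The pullback of $q$ takes the value $q(y_N)+q(z)$ at $u$. Here $y_N\in C(L)$ is the point of $\phi^{-1}(u)$ centred at $c_0$, and the points of $z$ are centred in the interior. So $q(z)=0$. As $N\to\infty$, the point $y_N$ tends to the tautological $L$-point. Thus $q(y_N)=s$ for large $N$, by Corollary \ref{const}(c).

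In general, apply this case to the field $K(T)$. We find a non-zero $h\in\mathcal O(T_K)$ such that $s$ comes from $Q$ over $T_h=\{h\ne0\}$. After an automorphism, we may assume that $T=T'\times U$ and that $h$ is monic of positive degree in the coordinate $t$ of $U$, with invertible constant term if $U=\Gm$. For an affine space this is Noether normalization. Otherwise let $t$ be a torus coordinate. Substitute $v_i+t^{e_i}+t^{-e_i}$ for the affine coordinates and $w_jt^{e'_j}$ for the other torus coordinates, with rapidly increasing exponents, and multiply $h$ by $t-1$ and a unit.

Put $\psi=h$ if $U=\bA^1$, and $\psi=h^2/t$ if $U=\Gm$. Then $\Gamma_\beta$ and $\Gamma_\gamma$ are finite correspondences $T_K\to T_h$. The section $s$ is defined on $\{|\psi|\le1\}$, hence on $Z=\{|\psi|\le\lambda\}$ for some $\lambda>1$. If $|\psi(x)|\le1$ and $t\notin Z$, then $|t-x|\ge1$, so
$|\beta/((t-x)\gamma)-1|\le\lambda^{-m}$.
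Theorem \ref{residue} gives $s=(\Gamma_\beta-\Gamma_\gamma)^\ast(s|_{T_h})$ for large $m$. This lies in $Q(\sT_K)$.
\end{proof}

\section{Strict cube invariance}\label{sec-strict}

\begin{thm}\label{strict}
If $G$ is overconvergent and cube invariant, then $H^i(\sY,G)\cong H^i(\sY\otimes\cube,G)$ for every log smooth modulus pair $\sY$ and every $i$.
\end{thm}

We call a pair \emph{standard} if it is a tensor product of copies of $\Gm$ and of pairs $\sA_a$ with $a\ge0$. We prove the theorem first for these.

\subsection{Reduction to two cases}

We use the following results of Saito \cite[Theorems 10.1 and 9.3, Corollary 8.6]{Sa}.

\begin{thm}\label{saito}
Let $G$ be a semipure cube invariant presheaf on modulus pairs satisfying $\mathrm{(R)}$, and let $\sY$ be a log smooth modulus pair.
\begin{itemize}
\item[$\mathrm{(a)}$] The sheaf $G^\#$ is semipure and cube invariant, and satisfies $\mathrm{(R)}$.
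\item[$\mathrm{(b)}$] The Nisnevich cohomology of $G^\#$ is the same on the fixed models $\sY$ and $\sY\otimes\cube$.
\item[$\mathrm{(c)}$] If $j$ is the inclusion of the complement of a smooth divisor of $\ol Y$ transversal to $Y^\infty$, then $R^ij_\ast G^\#=0$ on $\ol Y_\Nis$ for $i>0$.
\end{itemize}
\end{thm}

\begin{cor}\label{fixed}
If $G$ as above is a sheaf and $\sT$ is a standard modulus pair, then $H^i_\Nis(\ol T_K,G)=0$ for $i>0$.
\end{cor}
\begin{proof}
Write $\sT=\mathscr C\otimes\sY$ with $\mathscr C$ of dimension one, and let $j:\ol C\times\ol Y\to\bP^1\times\ol Y$ be the inclusion. The sheaf $j_\ast G_{\sT}$ contains $G_{\cube\otimes\sY}$, and the quotient is supported on $\{0,\infty\}\times\ol Y$. By (b) and (c), there are no higher direct images on $\ol Y$. The direct image is given by $G(\mathscr C\otimes-)$, which satisfies the same hypotheses. We conclude by induction.
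\end{proof}

Let $G$ be as in Theorem \ref{strict}, and let $F$ be the Nisnevich sheafification of its restriction to smooth schemes. The kernel of $G\to\omega^\ast F$ is a cube invariant boundary presheaf, and so is its separated quotient. The image $G'$ is semipure. Its sheafification $G'^\#\subset\omega^\ast F$ is overconvergent by Lemma \ref{coh-oc}. It is cube invariant by Theorem \ref{saito}(a), since for a subpresheaf of $\omega^\ast F$ this can be checked on the pairs $\cube_K$. (Sections of $F$ are determined generically: the subpresheaf of $G'$ of generically zero sections is a boundary presheaf, so Lemma \ref{rigidity} applies.)

By the long exact sequence, it is enough to prove Theorem \ref{strict} under the following assumption.
\begin{itemize}
\item[$(\star)$] $G$ is overconvergent and cube invariant, and is either a separated boundary presheaf or a semipure sheaf.
\end{itemize}

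\subsection{Cohomology of standard pairs}

Assume $(\star)$. We say that $\sT$ is \emph{acyclic} if $H^0(\sT_K,G)=G(\sT_K)$ and $H^i(\sT_K,G)=0$ for all $i>0$ and all function fields $K$. We omit $K$ from the notation, and put $\mathscr G_n=(\bP^1,n\{0\}+n\{\infty\})$.

\begin{lem}\label{laurent}
Let $\sB$ be a pair and let $w\in\mathcal O(\ol B)$ be invertible on $\sB^\circ$. Cover $\sB\otimes\bA^1$ by $\sU_1=\{|t|\le|w|\}$ and $\sU_2=\{|w|\le|t|\le1\}$, with intersection $\sU_{12}$. Then $G(\sU_1)\oplus G(\sU_2)\to G(\sU_{12})$ is surjective.
\end{lem}
\begin{proof}
The coordinate $\psi=t/w$ identifies $\sU_{12}$ with $\sB\otimes\Gm$. A section $s$ extends to some $\sB^{(1-\epsilon)}\otimes\mathscr G_n$, whose function $\rho$ is $\tilde\rho=\rho_\sB^{1-\epsilon}\langle\psi\rangle^n$.

Consider a valued point with $\tilde\rho>\rho_\sB$. There $\langle\psi\rangle^n>\rho_\sB^\epsilon$. Since $|w|^{-1}$ is bounded by a power of $\rho_\sB$, we have $|w|\ge\langle\psi\rangle^{-l}$ for a fixed $l\ge1$. For $|x|\le1$ we have $|t-x|\le\langle\psi\rangle$. We also have $|t-x|\ge|w|$ if $x\in\sU_2$ and $|\psi|<1$, or if $x\in\sU_1$ and $|\psi|>1$.

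Take $m>l+n$. At such a point $\gamma\ne0$, while $\alpha\ne0$ for $x\in\sU_2$ and $\beta\ne0$ for $x\in\sU_1$. So $\Gamma_\alpha^\ast s$ is defined on $\sU_2$, and $(\Gamma_\beta-2\Gamma_\gamma)^\ast s$ is defined on $\sU_1$. For $x\in\sU_{12}$, \eqref{cauchy} gives $|g_x-1|\le\langle\psi\rangle^{-n}\le\rho_\sB/\tilde\rho$. On the zero divisor of $(1-\tau)(t-x)\gamma^2+\tau\alpha\beta$ we have $|\tau|=|g_x-1|^{-1}$. This divisor is therefore a cube homotopy, and $s=\Gamma_\alpha^\ast s+(\Gamma_\beta-2\Gamma_\gamma)^\ast s$.
\end{proof}

\begin{prop}\label{standard}
Every standard pair is acyclic.
\end{prop}
\begin{proof}
\emph{Step 1: the pairs $T$ and $\sA_a\otimes T$.} For a boundary presheaf, use Lemma \ref{rigidity} and Theorem \ref{tate}. Let $G\subset\omega^\ast F$ be a semipure sheaf. Both pairs are acyclic for $\omega^\ast F$, by Lemma \ref{coh-oc} and Corollary \ref{fixed}. The quotient $\omega^\ast F/G$ is a separated boundary presheaf. Indeed, for proper $\sX$, any element of $F(\sX^\circ)$ lies in some $G(\sX^{(n)})$, and we can take $c=1/n$. So both pairs are acyclic for the quotient, hence for $G$.

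\emph{Step 2: the pairs $\sA_a^{\otimes r}\otimes T$.} We use induction on $r\ge1$, for all $T$ at once. Apply Lemma \ref{laurent} to $\sB=\sA_a^{\otimes r}\otimes T$, with $w$ the first coordinate. Then $\sB\otimes\bA^1$, $\sU_1\cong\sB\otimes\bA^1$ and $\sU_{12}\cong\sB\otimes\Gm$ are acyclic. The coordinates $t,w/t$ identify $\sU_2$ with $\sA_a^{\otimes(r+1)}\otimes T$. By Mayer--Vietoris, $\sU_2$ has no higher cohomology. Given $s\in H^0(\sU_2,G)$, write $s|_{\sU_{12}}=s_1+s_2$ with $s_i\in G(\sU_i)$. Then $s_1$ and $s-s_2$ glue to an element of $G(\sB\otimes\bA^1)$, so $s\in G(\sU_2)$.

\emph{Step 3: the pairs $\sT=\bigotimes_{i=1}^r\sA_{a_i}\otimes T$ with $a_i>0$.} Fix $\epsilon>0$. For large $a$ and $N_i=\lceil a/a_i\rceil$, we have $(1-\epsilon)a_i(N_i+1)\le a\le a_iN_i$. For $N=N_i$ and $N=N_i+1$, the $N$-th power map and its transpose give morphisms
\[
\sA_{a_i}\to\sA_a\to\sA_{(1-\epsilon)a_i}
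\]
whose composite is $N$ times the canonical morphism. Taking differences and tensor products, we see that $\sT\to\sT^{(1-\epsilon)}$ factors through a sum of copies of $\sA_a^{\otimes r}\otimes T$. By Step 2, it induces zero on $G^\#/G$ and on $H^i(-,G)$ for $i>0$. These presheaves satisfy (L), so they vanish on $\sT$.
\end{proof}

\begin{prop}\label{standard-cube}
For standard $\sT$, we have $H^i(\sT_K,G)\cong H^i(\sT_K\otimes\cube,G)$.
\end{prop}
\begin{proof}
Cover $\cube$ by $\bA^1$ and $\mathscr V=(\bP^1-\{0\},\infty)\cong\sA_1$. Use Proposition \ref{standard} and replace $G$ by $G(\sT_K\otimes-)$. We are reduced to the exactness of
\[
0\to G(k)\to G(\bA^1)\oplus G(\mathscr V)\to G(\Gm)\to0 .
\]
Take $\psi=t$ and $m>n+1$. For $|x|\ge1$, the roots of $\alpha$ satisfy $|t|=|x|^{1/m}$. So $\Gamma_\alpha$ is a morphism $\mathscr V\to\mathscr G_n$, and surjectivity follows from the formula in the proof of Lemma \ref{laurent} with $w=1$.

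Suppose that $s_1\in G(\bA^1)$ and $s_2\in G(\mathscr V)$ agree on $\Gm$. For large $n$ they extend to $(\bP^1,n\infty)$ and to $\mathscr V_n=(\bP^1,n\{0\}+\infty)$, and agree on $\mathscr G_n$. Linear interpolation between $\beta$ and $(t-x)\gamma$ is a homotopy $\bA^1\otimes\cube\to(\bP^1,n\infty)$. Hence
\[
s_1=(\Gamma_\beta-\Gamma_\gamma)^\ast s_1=(\Gamma_\beta-\Gamma_\gamma)^\ast s_2\quad\text{on }\bA^1 .
\]
The roots of $\beta$ satisfy $|t|=1$ if $|x|\le1$, and $|t|=|x|$ or $|t|=|x|^{-1/m}$ otherwise. So $\Gamma_\beta$ is a morphism $\cube\to\mathscr V_n$, and $s_1$ is constant by cube invariance.

Subtracting this constant and enlarging $n$ and $m$, we may assume that $s_2$ vanishes on $\mathscr G_n$. The polynomial $t^m-\tau xt^{m-1}+t-x$ defines a homotopy $\mathscr V\otimes\cube\to\mathscr V_n$. Indeed, its roots satisfy $|t|\le|x|\max(1,|\tau|)$, and those with $|t|<1$ satisfy $|t|^{1-m}=|\tau|$. Its ends are $\Gamma_\alpha$ and $[x]+\{t^{m-1}=-1\}$. Every term other than $[x]$ factors through $\mathscr G_n$, so $s_2=0$ on $\mathscr V$.
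\end{proof}

\subsection{End of the proof}

\begin{lem}\label{sky}
Let $E$ be a complex of Nisnevich sheaves on log smooth modulus pairs and \'etale maps, cohomologically bounded below. If $R\Gamma(\sT_K,E)=0$ for all standard modulus pairs $\sT$ and all $K$, then $E=0$.
\end{lem}
\begin{proof}
We show that the stalk at $y\in\ol Y$ vanishes, by induction on $n=\dim\mathcal O_{\ol Y,y}$. As $k$ is perfect, the henselization of $\sY$ at $y$ is that of some $(\bigotimes_{i=1}^n\sA_{a_i})_K$ at the origin, with $K=k(y)$. By induction, the cohomology sheaves of $E$ on $\bA^n_K$ have zero stalks at non-closed points. They are therefore direct sums of skyscraper sheaves. So the stalk at the origin is a direct summand of the global cohomology, which is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strict}]
We may assume $(\star)$. By Proposition \ref{standard-cube}, Lemma \ref{sky} applies to the cone of $R\Gamma(-,G)\to R\Gamma(-\otimes\cube,G)$.
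\end{proof}

\begin{cor}\label{blowup}
If $G$ is an overconvergent cube invariant semipure sheaf, then $H^i_\Nis(\ol Y,G)\cong H^i(\sY,G)$ for every log smooth modulus pair $\sY$.
\end{cor}
\begin{proof}
The two sides agree on standard pairs by Corollary \ref{fixed} and Proposition \ref{standard}. Apply Lemma \ref{sky}.
\end{proof}

\section{Morphisms of motives with modulus}

\subsection{Comparison with algebraic cycles}

The category $\MDM$ is the localization of the derived category of presheaves on modulus pairs which imposes Mayer--Vietoris triangles and cube invariance. Local isomorphisms are inverted in it, and the category $\mathbf{MDM}^{\mathrm{eff}}$ built from proper pairs is a full subcategory \cite[\S\S3--5]{KMSY3}. Any presheaf $P$ gives an object of $\MDM$ by restriction, and $M(\sX)$ is the object given by the representable presheaf $\Ztr(\sX)$.

Let $C_\ast P$ be the normalized cubical complex of $P(-\otimes\cube^{\otimes\bullet})$. As usual, the multiplication $\cube\otimes\cube\to\cube$ shows that its homology presheaves are cube invariant and that $P\to C_\ast P$ is invertible in $\MDM$.

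\begin{thm}\label{hom}
For every overconvergent presheaf $P$ and every log smooth modulus pair $\sY$,
\[
\mathbb H^i(\sY,C_\ast P)\xrightarrow{\cong}\Hom_{\MDM}(M(\sY),P[i]).
\]
\end{thm}
\begin{proof}
Let $I$ be the complex of presheaves $R\Gamma(-,C_\ast P)$. The direct sum totalization $C_\ast I$ satisfies Mayer--Vietoris and cube invariance, and is isomorphic to $P$ in $\MDM$. So the right hand side is $H^i(C_\ast I(\sY))$.

The homology presheaves of $C_\ast P$ are overconvergent and cube invariant. By Theorem \ref{strict} and finiteness of cohomological dimension, $I(\sY)\to I(\sY\otimes\cube^{\otimes n})$ is a quasi-isomorphism for all $n$. Hence $C_\ast I(\sY)\simeq I(\sY)$.
\end{proof}

Let $\sX$ be a pair and let $r\ge0$. Define $z_r(\sX)(\sY)$ as the group of cycles on $\sY^\circ\times\sX^\circ$, equidimensional of relative dimension $r$ over $\sY^\circ$, on whose support $\rho_\sX\le\rho_\sY$ wherever $\rho_\sX<\infty$. This is the modulus condition of \cite{Mi} for the non-effective pair $\sX\otimes\sY^{(-1)}$. It is preserved by morphisms in $\sY$, so $z_r(\sX)$ is a subpresheaf of $\omega^\ast z_{\mathrm{equi}}(\sX^\circ,r)$. For proper $\sX$ we have $z_0(\sX)=\Ztr(\sX)$.

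The presheaf $z_r(\sX)$ satisfies (R), because a Cartier divisor which is effective outside $Z$ becomes effective after adding a multiple of $Z$. Thus $z_r^+(\sX)=\bigcup_{\epsilon>0}z_r(\sX^{(1+\epsilon)})$ is overconvergent, and Theorem \ref{hom} applies to it. This gives the first assertion of Theorem \ref{main-2}.

\begin{cor}\label{cycles}
Let $\sX,\sY$ be modulus pairs with $\sY$ log smooth. The kernels and cokernels of
\[
\mathbb H^i(\sY,C_\ast z_r(\sX^{(m)}))\to\Hom_{\MDM}(M(\sY),z_r(\sX^{(m)})[i])
\]
are killed by the transition from $m+1$ to $m$. In particular, we have the following isomorphisms of pro-abelian groups.
\begin{itemize}
\item[$\mathrm{(a)}$] If $\ol X$ is proper, $\{H_n^S(\sX^{(m)})\}_m\cong\{\Hom(\bZ[n],M(\sX^{(m)}))\}_m$.
\item[$\mathrm{(b)}$] If $\ol X$ is affine, $\{\CH_r(\ol X|mX^\infty,n)\}_m\cong\{\Hom(\bZ[n],z_r(\sX^{(m)}))\}_m$.
\end{itemize}
\end{cor}
\begin{proof}
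The transition factors as $z_r(\sX^{(m+1)})\subset z_r^+(\sX^{(m)})\subset z_r(\sX^{(m)})$, and the comparison map is bijective for the middle term. For (b), note that $C_\ast z_r(\sX^{(m)})(k)$ is the complex of equidimensional cycles with modulus. For affine $\ol X$, its homology is pro-isomorphic to the higher Chow groups with modulus by \cite[Theorem 3.1]{KaM}.
\end{proof}

\begin{rem}
For proper $\sX$ we have $H_0^S(\sX)=\CH_0(\ol X|X^\infty)$. Suppose that $k$ is finite of odd characteristic and that $\ol X$ is normal and connected. By (a) and the theorem of Kerz and Saito \cite{KeS}, the degree zero part of $\varprojlim_m\Hom(\bZ,M(\sX^{(m)}))$ is the geometric part of $\pi_1^{\mathrm{ab}}(\sX^\circ)$, including its wild part.
\end{rem}

\begin{cor}\label{rsc}
For every Nisnevich reciprocity sheaf $F$, there is an object $G$ of $\MDM$ with $H^i_\Nis(Y,F)\cong\Hom(M(Y),G[i])$ for all smooth $Y$.
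\end{cor}
\begin{proof}
By definition, each section of $F$ gives a map $H_0C_\ast\Ztr(\sX)\to\omega^\ast F$ for some proper $\sX$. Let $G$ be the sum of the images of the corresponding $\Ztr^+(\sX)$. It is overconvergent and cube invariant, and it restricts to $F$ on smooth schemes. Since $C_\ast G=G$, Theorem \ref{hom} gives the result.
\end{proof}

\subsection{A counterexample for fixed modulus}

\begin{thm}\label{counter}
Let $\mathrm{char}(k)=p>0$ and $\sX=(\bP^2,pH)$, with interior $\bA^2$. The zero-cycle
\[
z=\sum_{c\in\mathbb F_p^\times}\bigl([1,c]-[0,c]-[1,0]+[0,0]\bigr)
\]
is non-zero in $\CH_0(\bP^2|pH)$, but it vanishes in $\Hom_{\MDM}(\bZ,M(\sX))$.
\end{thm}
\begin{proof}
Let $\phi=xy^{p-1}$. Consider a smooth projective curve $\nu:C\to\bP^2$ not contained in $H$, and a function $g\equiv1 \bmod p\nu^\ast H$. Near $\nu^{-1}(H)$ we can write $g=1+f^pv$, where $f$ is an equation of $\nu^\ast H$. Then $dg=f^pdv$, so $\phi\,d\log g$ is regular there. By the residue theorem, $\mathrm{Tr}\,\phi(\dv g)=0$. Thus $\mathrm{Tr}\,\phi$ defines a map $\CH_0(\bP^2|pH)\to k$. It sends $z$ to $p-1\ne0$.

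For the vanishing, put $b=p/(p-1)$. Since $1/p+1/b=1$, we have
\[
\min(|x|^p,|y|^b)\le|xy|\le\max(|x|^p,|y|^b).
\]
Define proper pairs $\sP_0,\sP_1,\sP_2,\sP$ with interior $\bA^2$ by
\begin{gather*}
\rho_0=\max(1,|x|,|y|,|xy|),\qquad \rho=\max(1,|x|^p,|y|^b),\\
\rho_1=\max(\rho_0,|x|^p),\qquad\rho_2=\max(\rho_0,|y|^b).
\end{gather*}
Then $\rho=\max(\rho_1,\rho_2)$ and $\rho_0=\min(\rho_1,\rho_2)$. A prime correspondence from a local pair has only one closed point. So by Lemma \ref{closed}, the sequence
\[
0\to\Ztr(\sP)\to\Ztr(\sP_1)\oplus\Ztr(\sP_2)\to\Ztr(\sP_0)\to0
\]
is locally exact, and gives a distinguished triangle in $\MDM$.

The projections $\pi_1(x,y)=(x,0)$ and $\pi_2(x,y)=(0,y)$ act on this sequence, and so does the idempotent $e=(1-\pi_1)(1-\pi_2)$. The map $(x,y,\tau)\mapsto(x,\tau y)$ is a cube homotopy from $\pi_1$ to the identity, on both $\sP_0$ and $\sP_1$. Likewise $(\tau x,y)$ is a cube homotopy from $\pi_2$ to the identity on $\sP_2$. Hence the summands cut out by $e$ vanish for these three pairs, and so $eM(\sP)=0$. In particular, the zero-cycle $e[1,1]$ vanishes in $\Hom(\bZ,M(\sP))$.

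Finally, the transpose of $(x,y)\mapsto(x,y^{p-1})$ is a morphism $\sP\to\sX$, and it sends $e[1,1]$ to $z$.
\end{proof}

If Theorem \ref{strict} held without (L), the proof of Theorem \ref{hom} would apply to $P=\Ztr(\bP^2,pH)$, contradicting Theorem \ref{counter}. This proves the last assertion of Theorem \ref{main-3}.

\begin{thebibliography}{KMSY3}
\bibitem[Ay]{Ay} J. Ayoub, \emph{Motifs des vari\'et\'es analytiques rigides}, M\'em. Soc. Math. Fr. 140--141 (2015).
\bibitem[Be1]{Be1} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.
\bibitem[Be2]{Be2} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).
\bibitem[BRS]{BRS} F. Binda, K. R\"ulling, S. Saito, \emph{On the cohomology of reciprocity sheaves}, arXiv:2010.03301.
\bibitem[BS]{BS} F. Binda, S. Saito, \emph{Relative cycles with moduli and regulator maps}, arXiv:1412.0385.
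\bibitem[FvdP]{FvdP} J. Fresnel, M. van der Put, \emph{Rigid analytic geometry and its applications}, Birkh\"auser, 2004.
\bibitem[KMSY1]{KMSY1} B. Kahn, H. Miyazaki, S. Saito, T. Yamazaki, \emph{Motives with modulus, I}, \'Epijournal G\'eom. Alg\'ebrique 5 (2021).
\bibitem[KMSY3]{KMSY3} B. Kahn, H. Miyazaki, S. Saito, T. Yamazaki, \emph{Motives with modulus, III: The categories of motives}, arXiv:2011.11859.
\bibitem[KaM]{KaM} W. Kai, H. Miyazaki, \emph{Suslin's moving lemma with modulus}, arXiv:1604.04356.
\bibitem[KeM]{KeM} S. Kelly, H. Miyazaki, \emph{Hodge cohomology with a ramification filtration, I, II}, arXiv:2306.06838, arXiv:2306.06864.
\bibitem[KeS]{KeS} M. Kerz, S. Saito, \emph{Chow group of $0$-cycles with modulus and higher-dimensional class field theory}, Duke Math. J. 165 (2016).
\bibitem[Ko]{Ko} J. Koizumi, \emph{Blow-up invariance of cohomology theories with modulus}, arXiv:2306.14803.
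\bibitem[KMS]{KMS} J. Koizumi, H. Miyazaki, S. Saito, \emph{Motivic homotopy theory with ramification filtrations}, arXiv:2504.02223.
\bibitem[MVW]{MVW} C. Mazza, V. Voevodsky, C. Weibel, \emph{Lecture notes on motivic cohomology}, Amer. Math. Soc., 2006.
\bibitem[Mi]{Mi} H. Miyazaki, \emph{Cube invariance of higher Chow groups with modulus}, J. Algebraic Geom. 28 (2019).
\bibitem[RS]{RS} K. R\"ulling, S. Saito, \emph{Ramification theory for reciprocity sheaves, III, Abbes--Saito formula}, preprint.
\bibitem[RY]{RY} K. R\"ulling, T. Yamazaki, \emph{Suslin homology of relative curves with modulus}, arXiv:1505.05922.
\bibitem[Sa]{Sa} S. Saito, \emph{Purity of reciprocity sheaves}, Adv. Math. 366 (2020); arXiv:1704.02442.
\bibitem[Sh]{Sh} A. Shiho, \emph{Blow-up invariance for Hodge--Witt sheaves with modulus}, arXiv:2405.07849.
\bibitem[Te]{Te} M. Temkin, \emph{Relative Riemann--Zariski spaces}, Israel J. Math. 185 (2011).
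\bibitem[vdP]{vdP} M. van der Put, \emph{Cohomology on affinoid spaces}, Compositio Math. 45 (1982).
\end{thebibliography}

\end{document}
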